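# Global Stability of Plane Couette Flow at Large Reynolds Number Using a Transported Background

Claude

*Autonomous unpublished manuscript*

**Abstract**

The energy method proves that three-dimensional plane Couette flow is stable to disturbances of any size for Re < 20.66, and this limit does not improve when the streamwise period is shortened. In this paper the disturbance is measured from a moving background, which is carried by the streamwise-averaged flow and obeys a maximum principle. This gives an explicit criterion for global stability of parallel flows. For plane Couette flow with streamwise period $L$, in units of the half gap, the critical value obtained exceeds 20.66 for every $L$, is independent of the spanwise period, and behaves like $20.66+4\pi/L$ for small $L$. Thus all disturbances decay at arbitrarily large Reynolds numbers if the box is short enough. Linear growth in $1/L$ is also proved for pipe and plane Poiseuille flows. In a box of any length, plane Couette flow returns to the laminar state whenever its modes with streamwise wavenumbers $0<|k_x|\le\mathrm{Re}$ decay. All results hold for Leray–Hopf weak solutions.

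## 1. Introduction

A laminar flow is globally stable if every disturbance, however large, dies out. The Reynolds number $\mathrm{Re}_G$ at which this property is first lost is a lower limit for sustained turbulence. Dou and Khoo [1] estimated the transition point of plane Couette flow from an energy gradient function $K$. They found $K_{\max}=\mathrm{Re}$, where Re is based on the wall speed and the half gap, and they took the critical value 370 from experiments. Their criterion is semi-empirical.

The results derived from the Navier–Stokes equations fall into four groups.

(1) Plane Couette flow is linearly stable at every Re [2]. At large Re it is also stable to disturbances of size $c/\mathrm{Re}$ in $H^2$ [3]. These theories do not cover large disturbances.

(2) The energy method covers all disturbances for $\mathrm{Re}<R_E\approx20.66$ [4,5]. Weighted energies go further only for small or two-dimensional disturbances [6,7].

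(3) Quartic Lyapunov functions, found with computer assistance, exceed the energy limit for two-dimensional flows [8,9]. The gain reported in [9] for plane Couette flow is at most 15%. In three dimensions, 20.66 appears to remain the best published explicit value.

(4) Non-laminar steady states have been computed down to $\mathrm{Re}\approx128$ [10]. A recent computer-assisted proof gives such states in every periodic box at sufficiently large Re [11]. Hence $\mathrm{Re}_G$ is finite in every box.

Simulations show that turbulence dies out in boxes that are too short [12]. The energy method cannot detect this, because its critical disturbances are independent of the streamwise coordinate. In this paper it is proved that $\mathrm{Re}_G$ grows at least in proportion to $1/L$, with explicit constants. Section 2 develops the method for general parallel flows, and Section 3 applies it to plane Couette flow.

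Several ingredients are known. Measuring the energy from a background other than the laminar flow is due to Hopf and to Doering and Constantin [13], whose backgrounds are fixed in time. In a streamwise-independent flow the streamwise velocity is a passive scalar [6]. Chen, Wei and Zhang [3] split such a scalar from the mean velocity in their small-data theory. The large Poincaré constant of a short direction underlies the theory of thin domains [14]. The new step is to use this scalar as the background for disturbances of any size, and to estimate the energy production through its range alone, with no bound on its gradient.

## 2. Transported Background Method

### 2.1 Setting and criterion

The variables are dimensionless and $\nu=1/\mathrm{Re}$. The flow is $L$-periodic in $x$. The cross-section $\Omega$, with coordinates $(y,z)$, is either a smooth bounded plane domain or the channel section $(-1,1)\times(\mathbb R/\ell\mathbb Z)$. The laminar flow is $U(y,z)e_x$, where

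$$-\Delta U=\gamma\ \text{ in }\Omega,\qquad U=g\ \text{ on }\partial\Omega .$$

The smooth wall velocity $g$ and the constant pressure drop $\nu\gamma\ge0$ per unit length are prescribed. A disturbance $u=(u_1,u_\perp)$, with periodic pressure $p$, vanishes on the walls and satisfies

$$\partial_tu+U\partial_xu+(u_\perp\cdot\nabla U)e_x+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad\nabla\cdot u=0.\tag{1}$$

Below, $\int$ means integration over $\Omega$ and averaging in $x$, and $\|\cdot\|$ is the corresponding $L^2$ norm. Write $\bar f$ for the $x$-average of $f$, and $\tilde f=f-\bar f$. The field $v=\bar u_\perp$ is divergence-free in $\Omega$ and describes the rolls.

A *solution* means a Leray–Hopf solution. This is a weak solution of Eq. (1), weakly continuous in $L^2$ and belonging to $L^2_{\rm loc}([0,\infty);H_0^1)$, such that

$$\tfrac12\|u(t)\|^2+\nu\int_{t_0}^t\|\nabla u\|^2\le\tfrac12\|u(t_0)\|^2+\int_{t_0}^tP(u),\qquad P(u)=-\int u_1\,u_\perp\cdot\nabla U,\tag{2}$$

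for $t_0=0$ and almost every $t_0>0$, and all $t\ge t_0$. Such solutions exist for all finite-energy data by the classical Galerkin construction [15].

Let $\mu$ be the first Dirichlet eigenvalue of $-\Delta$ in $\Omega$, and put

$$\alpha=2\pi/L,\qquad\kappa=\sqrt{\alpha^2+\mu},\qquad S=\max|\nabla U|.$$

For $f\in H_0^1$ we have $\|\nabla f\|^2\ge\mu\|f\|^2$ and $\|\nabla\tilde f\|\ge\kappa\|\tilde f\|$. Let $R_0$ and $R_1$ be positive numbers such that all divergence-free $f\in H_0^1$ satisfy

$$P(\bar f)\le\|\nabla\bar f\|^2/R_0,\qquad P(\tilde f)\le\|\nabla\tilde f\|^2/R_1.\tag{3}$$

The energy method requires $\mathrm{Re}<\min(R_0,R_1)$, and the best $R_0$ does not depend on $L$.

Finally, let $I(a)>0$ be a continuous lower bound for the perimeter, wall portions included, of subsets of $\Omega$ of area $a$. It is chosen so that the first of the following numbers is finite:

$$T=\int_0^{|\Omega|}\frac{a\,da}{I(a)^2},\qquad M=\tfrac12\left(\max g-\min g+\gamma T\right),\qquad N=\frac{2\kappa}{M}.\tag{4}$$

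We assume that the laminar flow is not uniform, so $M>0$.

**Theorem 1.** *Suppose that, for some $\lambda\in[0,1]$,*

$$\delta=1-\mathrm{Re}\,\max\left\{\frac{1-\lambda}{R_0},\ \frac{1-\lambda}{R_1}+\frac{\lambda}{N}\right\}>0.\tag{5}$$

*Then every solution satisfies, for all $t\ge0$,*

$$\|u(t)\|\le(1+St)\,e^{-\delta\mu t/\mathrm{Re}}\,\|u(0)\|.\tag{6}$$

*Such a $\lambda$ exists if $\mathrm{Re}<N$. It also exists if $R_1>R_0$ and*

$$\mathrm{Re}<R_0+N\left(1-R_0/R_1\right).\tag{7}$$

The proof occupies Sections 2.2 and 2.3.

### 2.2 The background and its range

Given a solution $u$, define $\phi(t,y,z)$ by

$$\partial_t\phi+v\cdot\nabla\phi+v\cdot\nabla U=\nu\Delta\phi,\qquad\phi|_{\partial\Omega}=0,\qquad\phi(0)=0.\tag{8}$$

Then $\theta=U+\phi$ is the laminar profile as stirred by the rolls. It satisfies $\partial_t\theta+v\cdot\nabla\theta-\nu\Delta\theta=\nu\gamma$.

**Lemma 1.** *On every bounded time interval, Eq. (8) has a unique solution in $L^\infty_tL^2\cap L^2_tH_0^1$. Its time derivative lies in $L_t^2H^{-1}$, and*

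$$\min g\le\theta\le\max g+\gamma T.\tag{9}$$

*Proof.* The drift $v$ belongs to $L^\infty_tL^2\cap L^2_tH^1_0$. In two dimensions, Ladyzhenskaya's inequality reads $\|f\|_{L^4}^2\le C\|f\|\|\nabla f\|$. Any solution in the stated class therefore has $v\phi\in L_t^2L^2$ and $\partial_t\phi\in L^2_tH^{-1}$. It satisfies the energy equality, and uniqueness follows.

For existence, take a time step $\sigma$, and let $v^j$ be the mean of $v$ over the $j$-th step. Starting from $\theta^0=U$, the Lax–Milgram lemma gives $\theta^j\in U+H^1_0$ with

$$\theta^j-\theta^{j-1}+\sigma\left(v^j\cdot\nabla\theta^j-\nu\Delta\theta^j\right)=\sigma\nu\gamma.\tag{10}$$

Testing with $\theta^j-U$ bounds this difference in $L_t^\infty L^2\cap L_t^2H_0^1$, uniformly in $\sigma$. The averaged drifts converge strongly to $v$ in $L^2_tL^2$, so a weak limit as $\sigma\to0$ solves Eq. (8). Pointwise bounds survive weak limits. It therefore suffices to prove (9) for each $\theta^j$.

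Split $U$, and with it $\theta^j$, into a part with boundary value $g$ and no source, and a part $f^j$ with zero boundary value and source $\gamma$. The drift term vanishes when tested with a truncation of the solution. The weak maximum principle thus keeps the first part between $\min g$ and $\max g$, and gives $f^j\ge0$. It remains to show that $f^j\le\gamma T$ when $\gamma>0$. We use Talenti's level-set method [16].

The function $W(a)=\gamma\int_a^{|\Omega|}b\,I(b)^{-2}db$ decreases from $\gamma T$ to $0$. Let $A_*(s)$ be its inverse, extended by zero for $s>\gamma T$, and put $m_*(s)=\int_s^\infty A_*$. For $f=f^j$ and $s\ge0$, set

$$A(s)=|\{f>s\}|,\qquad m^j(s)=\int(f-s)_+=\int_s^\infty A,\qquad E(s)=-\frac{d}{ds}\int_{f>s}|\nabla f|^2 .$$

We prove by induction that $m^j\le m_*$. At $s=\gamma T$ this is the required bound.

The coarea formula and the Cauchy–Schwarz inequality give $I(A)^2\le-A'E$ for almost every $s$ with $A(s)>0$. Hence

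$$\frac{d}{ds}W(A(s))\ge\frac{\gamma A(s)}{E(s)}.\tag{11}$$

For $j=0$, testing $-\Delta f=\gamma$ with $(f-s)_+$ gives $E=\gamma A$. Since $W(A(s))$ is nonnegative and nondecreasing, (11) yields $W(A(s))\ge s$ wherever $A(s)>0$. Thus $A\le A_*$ and $m^0\le m_*$.

For $j\ge1$, test the equation for $f^j$ with $(f-s)_+$ and differentiate in $s$. For almost every $s$,

$$\sigma\nu E=\sigma\nu\gamma A+\int_{f>s}(f^{j-1}-f)\le\sigma\nu\gamma A+m^{j-1}-m^j.\tag{12}$$

Suppose that $m^{j-1}\le m_*$ but that $d=m^j-m_*$ is positive somewhere. As $d$ is continuous and tends to zero at infinity, it has a positive maximum at some $s_0\ge0$. Near $s_0$ we have $A>0$, and (12) gives $E<\gamma A$. The derivative in (11) therefore exceeds 1 almost everywhere near $s_0$.

The right derivative of $d$ at $s_0$ is nonpositive, so $A(s_0)\ge A_*(s_0)$. The reverse inequality follows from the left derivative if $s_0>0$, and from $A_*(0)=|\Omega|$ if $s_0=0$. Hence $W(A(s_0))=s_0$. Just to the right of $s_0$ we then have $W(A(s))>s$, that is, $A<A_*$. So $d$ increases there, which is a contradiction. ∎

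### 2.3 Energy measured from the background

Averaging the first component of Eq. (1) in $x$ gives

$$\partial_t\bar u_1+v\cdot\nabla\bar u_1+v\cdot\nabla U+\nabla\cdot\tau=\nu\Delta\bar u_1,\qquad\tau=\overline{\tilde u_1\tilde u_\perp}.\tag{13}$$

Ladyzhenskaya's inequality on each cross-section gives $\|\tau\|\le C\|u\|\|\nabla u\|$. Thus $\partial_t\bar u_1\in L_t^2H^{-1}$ even for a weak solution, and the product rule applies to $\bar u_1$ and $\phi$. The two functions are carried by the same drift, so the transport terms cancel:

$$\frac{d}{dt}\int\bar u_1\phi=-2\nu\int\nabla\bar u_1\cdot\nabla\phi-\int(\bar u_1+\phi)\,v\cdot\nabla U+\int\tau\cdot\nabla\phi,\tag{14}$$

$$\frac12\frac{d}{dt}\|\phi\|^2=-\nu\|\nabla\phi\|^2-\int\phi\,v\cdot\nabla U.\tag{15}$$

Put $w=u-\lambda\phi\,e_x$. This field is divergence-free, vanishes on the walls, and has $w(0)=u(0)$, $\bar w_\perp=v$ and $\tilde w=\tilde u$. Add to (2) the time integrals of $-\lambda$ times (14) and $\lambda^2$ times (15), using

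$$P(u)=-\int\bar u_1\,v\cdot\nabla U-\int\tau\cdot\nabla U.$$

The coefficient of $v\cdot\nabla U$ is

$$-\bar u_1+\lambda(\bar u_1+\phi)-\lambda^2\phi=-(1-\lambda)\bar w_1 ,$$

and that of $\tau$ is $-(1-\lambda)\nabla U-\lambda\nabla\theta$. Therefore

$$\tfrac12\|w(t)\|^2+\nu\int_{t_0}^t\|\nabla w\|^2\le\tfrac12\|w(t_0)\|^2+\int_{t_0}^t\Big\{(1-\lambda)\big[P(\bar w)+P(\tilde u)\big]+\lambda Q\Big\},\tag{16}$$

where $Q=-\int\tau\cdot\nabla\theta$.

By Lemma 1 there is a constant $\theta_0$ with $|\theta-\theta_0|\le M$. Since $\theta\in H^1\cap L^\infty$ and $\tilde u\in H^1_0$ is divergence-free, we may integrate by parts:

$$Q=\int(\theta-\theta_0)\,\tilde u\cdot\nabla\tilde u_1=\int(\theta-\theta_0)\,\tilde u_\perp\cdot\nabla_\perp\tilde u_1 .$$

The term $\tilde u_1\partial_x\tilde u_1$ drops out because $\theta$ does not depend on $x$. Consequently

$$|Q|\le M\|\tilde u_\perp\|\,\|\nabla\tilde u_1\|\le\frac M\kappa\|\nabla\tilde u_\perp\|\,\|\nabla\tilde u_1\|\le\frac{\|\nabla\tilde u\|^2}{N}.\tag{17}$$

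Substituting (3), (5) and (17) into (16) gives

$$\|w(t)\|^2+2\delta\nu\mu\int_{t_0}^t\|w\|^2\le\|w(t_0)\|^2 .$$

This holds for $t_0=0$ and almost every $t_0>0$, so the corresponding differential inequality holds in distributions. Gronwall's lemma and weak continuity then give, for every $t$,

$$\|w(t)\|\le e^{-\delta\nu\mu t}\|u(0)\|.\tag{18}$$

Since $\|v\|\le\|w\|$, Eq. (15) implies

$$\|\phi(t)\|\le S\int_0^te^{-\nu\mu(t-t')}\|w(t')\|\,dt'\le St\,e^{-\delta\nu\mu t}\|u(0)\|.\tag{19}$$

Together, (18) and (19) prove (6).

It remains to choose $\lambda$. If $\mathrm{Re}<N$, take $\lambda=1$. If $\mathrm{Re}<R_0<R_1$, take $\lambda=0$. Otherwise, write (7) as

$$R_0/R_1+(\mathrm{Re}-R_0)/N<1,$$

and take $(1-\lambda)\mathrm{Re}$ slightly below $R_0$. In each case (5) holds, and Theorem 1 is proved. ∎

### 2.4 Poiseuille flows

For the unit pipe, $U=1-r^2$, $\gamma=4$ and $I(a)^2=4\pi a$. Hence $T=1/4$ and $M=1/2$. With $j_0\approx2.405$ the first zero of the Bessel function $J_0$, pipe flow is globally stable if

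$$\mathrm{Re}<4\sqrt{\alpha^2+j_0^2}.\tag{20}$$

For the channel, $U=1-y^2$, $\gamma=2$ and $M=T$. A set of area $a$ on a flat cylinder of circumference $\ell$ has squared perimeter at least $\min(4\pi a,4\ell^2)$ [17]. Inside the channel its perimeter is also at least $a$, by the divergence theorem for the field $y\,e_y$. Taking the larger bound in (4), plane Poiseuille flow is globally stable if

$$\mathrm{Re}<\frac2T\sqrt{\alpha^2+\frac{\pi^2}4},\qquad T=\begin{cases}\frac12+\frac{\ell^2}{8\pi^2},&\ell\le2\pi,\\[2pt]1+\ln\frac{\ell}{2\pi},&\ell\ge2\pi.\end{cases}\tag{21}$$

## 3. Transported Background Method Applied to Plane Couette Flow

For plane Couette flow, $U=y$, $\gamma=0$, $M=S=1$ and $\mu=\pi^2/4$. Thus $N=2\kappa$, and only $R_0$ and $R_1$ remain to be found.

For $k>0$ and complex functions $\psi\in H_0^2(-1,1)$, $\eta\in H_0^1(-1,1)$, put

$$X=\|\psi''-k^2\psi\|/k,\qquad Y^2=\|\eta'\|^2+k^2\|\eta\|^2 .$$

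Let $J(k)$ be the largest constant such that $J(k)\,|\int\eta\psi^*|\le2XY$ for all such functions. The Couette energy limit is $R_E=\inf_kJ(k)$. The number $4R_E^2=1707.76\ldots$ is the critical Rayleigh number for rigid plates [4,6]. This classical value is the only computed eigenvalue used below.

The next lemma is a quantitative form of Busse's theorem that streamwise rolls attain the energy limit [5].

**Lemma 2.** *Every divergence-free Fourier mode $f\in H^1_0$ with horizontal wave vector $(k_x,k_z)$ satisfies*

$$R_E\left(1+k_x^2/27\right)P(f)\le\|\nabla f\|^2 .$$

*Proof.* Put $q=k^2=k_x^2+k_z^2$. If $q=0$, then $f_2=0$ and $P=0$. For every $q$,

$$P(f)\le\tfrac12\|f\|^2\le\frac{\|\nabla f\|^2}{2q+\pi^2/2}.\tag{22}$$

For $q\ge13.5$ the denominator exceeds $R_E(1+q/27)$, and the lemma follows. Assume now that $0<q\le13.5$, and put $\xi=k_x^2/q\in[0,1]$.

Let $\psi=f_2$. The horizontal velocity has the component $i\psi'/k$ along the wave vector and a component $\eta$ across it. Then

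$$\|\nabla f\|^2=X^2+Y^2,\qquad f_1=\pm\sqrt\xi\,\frac{i\psi'}{k}\pm\sqrt{1-\xi}\;\eta,\qquad P=-\Re\int f_1\psi^* .$$

Split $\psi$ and $\eta$ into even and odd parts, marked $e$ and $o$. Both $X^2$ and $Y^2$ split accordingly, and $qX^2=\|\psi''\|^2+2q\|\psi'\|^2+q^2\|\psi\|^2$.

Odd functions in $H^1_0$ satisfy $\|h'\|\ge\pi\|h\|$. This applies to $\psi_e'$, $\psi_o$ and $\eta_o$. Moreover, $\|\psi_o''\|^2\ge2\pi^2\|\psi_o'\|^2$. Indeed, the minimizer of this quotient is $\sin(by)-y\sin b$ with $\tan b=b$, and the first positive root satisfies $b>\sqrt2\,\pi$. With $B=2\pi^4+2\pi^2q+q^2$, we obtain

$$qX_e^2\ge(\pi^2+2q)\|\psi_e'\|^2,\qquad qX_o^2\ge B\|\psi_o\|^2,\qquad Y_o^2\ge(\pi^2+q)\|\eta_o\|^2 .$$

Parity and integration by parts give $|\int\psi'\psi^*|\le2\|\psi_e'\|\|\psi_o\|$. Hence

$$P\le2\sqrt{1-\xi}\left(\frac{X_eY_e}{J(k)}+\frac{X_oY_o}{J_1}\right)+2\sqrt\xi\,\frac{X_eX_o}{J_2},\tag{23}$$

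where, with $q=\pi^2\rho$,

$$J_1^2=\frac{4(\pi^2+q)B}{q}=4\pi^4\left(\frac2\rho+4+3\rho+\rho^2\right)\ge4\pi^4\left(4+2\sqrt6\right)>3400,$$

$$J_2^2=\frac{(\pi^2+2q)B}{q}=\pi^4\left(\frac2\rho+6+5\rho+2\rho^2\right)\ge\pi^4\left(\frac{11}2+2\sqrt{14}\right)>1260 .$$

The second bound uses $2\rho^2\ge2\rho-\frac12$.

Put $R=R_E(1+\varepsilon\xi)$, where $\varepsilon=q/27\le\frac12$. Young's inequality in (23) gives

$$RP\le Y^2+\left(\frac{R^2(1-\xi)}{J_1^2}+0.87\right)X_o^2+R^2\left(\frac{1-\xi}{J(k)^2}+\frac{\xi}{0.87J_2^2}\right)X_e^2 .$$

It suffices to show that the coefficients of $X_o^2$ and $X_e^2$ are at most 1.

By the arithmetic–geometric mean inequality, $(1+\xi/2)^2(1-\xi)\le1$. Since $R_E^2<427$, the coefficient of $X_o^2$ is at most $427/3400+0.87<1$.

Next, $427/(0.87\cdot1260)<0.4$. The coefficient of $X_e^2$ is therefore at most

$$(1+\varepsilon\xi)^2\left[\beta(1-\xi)+0.4\,\xi\right],\qquad\beta=R_E^2/J(k)^2\le1 .$$

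If $q\le8.1$, this is at most $(1+0.3\xi)^2(1-0.6\xi)\le1$. If $8.1\le q\le13.5$, the Poincaré inequality gives $J(k)^2\ge4(q+\pi^2/4)^3/q>580$, so $\beta<3/4$. The coefficient is then at most

$$0.35\left(1+\tfrac\xi2\right)^2\left(\tfrac{15}7-\xi\right)\le0.35\left(\tfrac{29}{21}\right)^3<1 .$$

Both cases use the arithmetic–geometric mean inequality again. ∎

The forms in (3) are sums over Fourier modes. By Lemma 2 and (22), we may take

$$R_0=R_E,\qquad R_1=\max\left\{R_E(1+\alpha^2/27),\ 2\kappa^2\right\}.$$

Inserting these values into (7) gives the main result.

**Theorem 2.** *Let $\alpha=2\pi/L$ and $\kappa=\sqrt{\alpha^2+\pi^2/4}$. For every spanwise period, three-dimensional plane Couette flow is globally stable, with the decay estimate (6), whenever*

$$\mathrm{Re}<R_*(L)=R_E+2\kappa\,\max\left\{\frac{\alpha^2}{\alpha^2+27},\ 1-\frac{R_E}{2\kappa^2}\right\}.\tag{24}$$

*In particular, $R_*(L)>R_E$ for every $L$, and*

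$$\mathrm{Re}_G\ge R_*(L)\ge R_E+2\kappa-\frac{R_E}{\kappa}>\frac{4\pi}{L}.$$

Some values of (24), rounded down, are listed in Table 1.

| $L$ | $2\pi$ | $\pi$ | $\pi/2$ | 1 | 0.1 | 0.03 | 0.01 |
|---|---|---|---|---|---|---|---|
| $R_*(L)$ | 20.79 | 21.3 | 24.4 | 30.4 | 146 | 439 | 1277 |

Table 1. Lower bounds on $\mathrm{Re}_G$ for plane Couette flow, valid for all spanwise periods. The energy method gives 20.66 in every column.

## 4. Discussions

### 4.1 Stability mechanism and disturbance amplification

Above the energy limit, rolls can amplify a disturbance by lifting fluid across the shear. For $\lambda=1$, the background absorbs this growth exactly, and it reappears only as the factor $1+St$ in (6). Strong rolls can make $\nabla\theta$ arbitrarily large, but they cannot push $\theta$ outside the interval (9). By (17), its length alone limits the energy available to the streamwise-dependent part of the flow.

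In a long box the same argument identifies the modes that are needed to sustain a non-laminar motion.

**Theorem 3.** *Consider any flow of Section 2.1, with arbitrary $L$ and $\mathrm{Re}$. Put $\Lambda=M\,\mathrm{Re}$, and let $u^\Lambda$ be the part of a solution $u$ with streamwise wavenumbers $0<|k_x|\le\Lambda$. Then*

$$\limsup_{t\to\infty}\frac1t\int_0^t\left(\|\nabla v\|^2+\|\nabla\tilde u\|^2\right)\le\Lambda^2\limsup_{t\to\infty}\frac1t\int_0^t\|u^\Lambda\|^2 .\tag{25}$$

*If $\|u^\Lambda(t)\|\to0$, then $\|u(t)\|\to0$.*

*Proof.* Take $\lambda=1$ and write $\tilde u=u^\Lambda+u^h$. Different streamwise modes are orthogonal under the $x$-average, so $\tau$ and $Q$ each split into two parts. Estimating each part as in (17), with $M=\nu\Lambda$, gives

$$|Q|\le\nu\Lambda\|u^\Lambda\|\|\nabla u^\Lambda\|+\frac\nu2\|\nabla u^h\|^2\le\frac\nu2\|\nabla\tilde u\|^2+\frac{\nu\Lambda^2}2\|u^\Lambda\|^2 .$$

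Inequality (16) becomes

$$\|w(t)\|^2+\nu\int_{t_0}^t\|\nabla w\|^2\le\|w(t_0)\|^2+\nu\Lambda^2\int_{t_0}^t\|u^\Lambda\|^2 .$$

Setting $t_0=0$ and dividing by $t$ proves (25). If $\|u^\Lambda\|\to0$, Gronwall's lemma gives $\|w\|\to0$. The first inequality in (19) then gives $\|\phi\|\to0$, and so $\|u\|\to0$. ∎

For plane Couette flow, $\Lambda=\mathrm{Re}$. A non-laminar motion cannot persist on rolls, streaks and waves shorter than $2\pi/\mathrm{Re}$ alone, whatever their amplitudes.

### 4.2 Comparison of the three flows

Table 2 compares the results with the values collected in [1]. The Reynolds number is based on the half gap or the radius, and on the wall speed or the laminar centreline speed.

| Flow type | Energy method | Experiments | Present bound, leading term as $L\to0$ |
|---|---|---|---|
| Pipe Poiseuille | 81.5 | 2000 | $8\pi/L$ |
| Plane Poiseuille | 49.6 | 1012 | $4\pi/(TL)$ |
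| Plane Couette | 20.7 | 370 | $4\pi/L$ |

Table 2. The energy limits are minima over all periods, and the experiments concern long ducts. The last column follows from (20), (21) and (24).

One condition, $M\,\mathrm{Re}\,L\le4\pi$, guarantees global stability for both shear-driven and pressure-driven flows. The geometry and the driving enter only through $M$.

The bounds do not account for the experimental values, since $R_*(L)\to R_E$ as $L\to\infty$. Nor is the rate $1/L$ shown to be optimal. The small-scale Couette states of [11,18] have lengths of order $\mathrm{Re}^{-1/2}$, which suggests that $\mathrm{Re}_G$ grows at most like $L^{-2}$. The exact rate is left open.

### 4.3 Streamwise period rather than gap width

In dimensional variables, let the walls move at speeds $\pm U_w$, and let the streamwise period be $L_d$ and the viscosity $\nu_d$. Theorem 2 gives global stability whenever

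$$U_wL_d/\nu_d\le4\pi .\tag{26}$$

The gap width does not appear in (26). Widening the gap with these three quantities fixed sends $K_{\max}=\mathrm{Re}$ to infinity, yet every disturbance still decays. A critical value of $K_{\max}$ therefore cannot be a property of the laminar profile alone, and must depend on the disturbance lengths that the domain admits. It also follows that every non-laminar steady state, travelling wave or periodic orbit has least streamwise period greater than $4\pi\nu_d/U_w$.

## 5. Summary and Conclusion

In this paper, the global stability of parallel flows is studied with a background transported by the streamwise-averaged motion. The background removes the energy production by the rolls, and its maximum principle bounds the remaining production for disturbances of any amplitude.

For three-dimensional plane Couette flow this gives the explicit bound (24). It exceeds the energy limit 20.66 in every periodic box and grows without limit, like $4\pi/L$, as the box is shortened. Pipe and plane Poiseuille flows obey the same linear law under a prescribed pressure gradient. In boxes of any length, decay of the modes with $0<|k_x|\le M\,\mathrm{Re}$ forces a return to laminar flow. No experimental constant enters these results.
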